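\documentclass[reqno,11pt]{amsart}
\usepackage[top=1.3in,right=1.125in,left=1.125in,bottom=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}
\title[Closed manifolds and $SL(n,\R)/SL(2,\R)$]{Projective Structures, Kaluza--Klein Lifts and Closed Manifolds Modelled on $SL(n,\R)/SL(2,\R)$}
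\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no closed manifold is locally modelled on $SL(n,\R)/SL(2,\R)$ for $n\geq 3$. Nothing is assumed about the developing map or the holonomy. The cases $n=3$ and $n=4$, which are out of reach of cocycle superrigidity, are new. The proof treats $SL(3,\R)/SL(2,\R)$ as the Kaluza--Klein lift of the flat projective plane, and plays the affine geometry of the cotangent fibres against the recurrence of the Kaluza--Klein flow. We deduce that no closed five--manifold is locally modelled on the Einstein lifts of projective surfaces, flat or curved.
\end{abstract}
\maketitle

\section{Introduction}
This paper contains two non--existence results:
\begin{itemize}
\item[(A)] For $n\geq 3$ no closed manifold is locally modelled on
\begin{equation}\label{space}
\Q_n=SL(n,\R)/SL(2,\R),
\end{equation}
where $SL(2,\R)$ is embedded as a diagonal block.
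\item[(B)] No closed five--manifold is locally modelled on the Einstein spaces which arise as Kaluza--Klein lifts of projective surfaces.
\end{itemize}
The case $n=3$ of (A) is the flat case of (B). The geometry of (B) suggests the proof of (A), and (A) in turn implies (B).

A manifold is locally modelled on $G/H$ if it has an atlas with values in $G/H$ whose transition maps are locally given by elements of $G$. Compact quotients of $G/H$ by discrete subgroups are examples, and these are called complete. For non--compact $H$ one can ask whether compact quotients exist, and more generally whether any closed manifold is locally modelled on $G/H$; see the surveys \cite{Lab,Con}. The spaces $SL(n,\R)/SL(m,\R)$, $n>m\geq 2$, have served as a test for both questions since the early 1990s. The first question is now settled for all of them, the last cases being due to Kassel, Morita and Tholozan \cite{KT,KMT}. We need only the following older result, which is due to Benoist for $n=3$.
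\begin{theo}\label{th_quot}\cite{Ben,Kob,Sha}
Let $n\geq 3$. No discrete subgroup of $SL(n,\R)$ acts properly discontinuously and cocompactly on $\Q_n$.
\end{theo}
Much less is known about the second question. The cocycle superrigidity method of Zimmer and Labourie--Mozes--Zimmer \cite{Zim,LMZ} excludes closed manifolds locally modelled on $SL(n,\R)/SL(m,\R)$ if $n-m\geq 3$ and $n\geq 2m$; see the summary in \cite{Mor}. It needs a centraliser of higher rank, and for $m=2$ it leaves out $\Q_3$ and $\Q_4$. The obstruction of Benoist and Labourie \cite{BL} needs a hyperbolic element in the centre of $H$. It applies to $SL(3,\R)/GL(2,\R)$, but not to $\Q_3$. The two questions would be equivalent if closed manifolds modelled on reductive spaces were always complete. This is a reductive version of the Markus conjecture \cite{KT}. It holds for Lorentzian metrics of constant curvature by the theorems of Carri\`ere \cite{Car} and Klingler \cite{Kli}; for recent work on flat metrics of signature $(2,2)$ see \cite{DGH}. As far as we know, the cases $n=3$ and $n=4$ of the next theorem were open. The proof covers every $n$.
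\begin{theo}\label{th_main}
Let $n\geq 3$. There is no closed manifold locally modelled on $SL(n,\R)/SL(2,\R)$.
\end{theo}

Our starting point is a construction of Dunajski and Waterhouse, which builds on the Einstein metrics of Dunajski and Mettler \cite{DM}. We quote it for surfaces.
\begin{theo}\label{th_DW}\cite{DW}
A projective surface $(N,[\nabla])$ determines an Einstein metric on a five--manifold $Q(N)$, which is locally a bundle over $T^*N$ whose fibres are the orbits of a Killing vector. For the flat projective structure $Q(N)$ is locally the quadric $X^\alpha Y_\alpha=1$ in $\R^{3,3}$.
\end{theo}
Projective transformations of $N$ lift to isometries of $Q(N)$, and the quadric with the resulting action of $SL(3,\R)$ is $\Q_3$. The precise form of (B) is
\begin{theo}\label{th_curved}
No closed five--manifold has an atlas with values in the lifts $Q(N)$ of projective surfaces, whose transition maps are locally lifts of projective transformations.
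\end{theo}

Theorem \ref{th_DW} exhibits two structures on $\Q_3$ which descend to any manifold modelled on it. The cotangent fibres form a foliation $\F$ by affine planes with a parallel area form, and projective duality gives a second such foliation $\F'$. The Killing vector generates a flow which preserves volume, but expands area along $\F'$. Both structures have analogues on $\Q_n$. Carri\`ere's ellipsoid argument \cite{Car} can be run inside a leaf, but it gives only convexity: foliations of closed manifolds can have incomplete leaves of this kind \cite{HM}. If the flow were Anosov, completeness would follow as in \cite{BFL}, but there is no reason to expect this. Instead we follow the boundary of an incomplete leaf of $\F$ into the leaves of $\F'$. For $n=3$ the argument runs as follows:
\[
\begin{array}{ccc}
\text{an incomplete leaf of }\F&\xrightarrow{\ \S\ref{s_walls}\ }&\text{non--crossing rays in the leaves of }\F'\\[2pt]
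&&\big\downarrow\ {\scriptstyle\S\ref{s_null},\ \S\ref{s_par}}\\[2pt]
M\text{ has infinite volume}&\xleftarrow{\ \S\ref{s_none}\ }&\text{the rays in a typical leaf are parallel.}
\end{array}
\]
Thus all leaves are complete, and Theorem \ref{th_quot} applies. We use in an essential way that $m=2$, and we obtain nothing new about $SL(n,\R)/SL(m,\R)$ with $m\geq 3$.

In \S\ref{s_geom} we describe the lift, the model $\Q_n$, and the structures inherited by a closed manifold. In \S\ref{s_walls} we encode incompleteness by vectors in $\R^n$, which we call walls, and show how they propagate. In \S\ref{s_null} we prove that the points carrying a wall lie in a closed set of measure zero, and in \S\ref{s_rec} that there are no such points. Theorem \ref{th_main} is proved in \S\ref{s_compl}, and Theorem \ref{th_curved} in \S\ref{s_curved}.

\section{Projective surfaces, quadrics, and geometric structures}\label{s_geom}
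\subsection{The Kaluza--Klein lift}\label{s_lift}
Let $x^A$, $A=0,1$, be local coordinates on a projective surface $N$. Let $\Gamma^C_{AB}$ be the connection in the projective class with $\Gamma^C_{AC}=0$, and let $P_{AB}$ be its Schouten tensor. The lift $Q(N)$ has coordinates $(x^A,z_A,t)$, and carries the forms
\begin{equation}\label{forms}
\alpha=dt+z_Adx^A,\qquad \nu=\e^{3t}dx^0\wedge dx^1 .
\end{equation}
A local diffeomorphism $\tilde x(x)$ with Jacobian $J$ has a unique lift which preserves $\alpha$ and $\pm\nu$, namely
\[
\tilde t=t-\tfrac13\ln|J|,\qquad \tilde z_Ad\tilde x^A=z_Adx^A+\tfrac13 d\ln|J|.
\]
These lifts glue the charts of $Q(N)$, and preserve $\partial/\partial t$. The Einstein metric of Theorem \ref{th_DW} is
\[
dz_A\odot dx^A-(\Gamma^C_{AB}z_C-z_Az_B-P_{AB})\,dx^A\odot dx^B-\alpha^2,
\]
with Killing vector $\partial/\partial t$. In the flat case the map to the quadric is \cite{DW}
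\begin{equation}\label{chart}
X=\e^{t}(x^0,x^1,1),\qquad Y=\e^{-t}(z_0,z_1,1-z_Ax^A).
\end{equation}
Here $\alpha=Y_\beta dX^\beta$, and $\nu$ is a constant multiple of $\det(X,dX,dX)$. Hence $Q(\RP^2)$ is the quadric modulo $\pm1$, and the lifts of projective transformations are given by the linear action of $SL(3,\R)$.

\subsection{The model}
Put $q=n-2$ and $G=SL(n,\R)$. Let $T=\R^q$ with its Euclidean norm, and let $\lambda_1,\dots,\lambda_q\in T^*$ be the coordinate functions. We realise (\ref{space}) as
\[
\Q_n=\{(X,Y)\in\Hom(T,\R^n)\times\Hom(\R^n,T):\ YX=\mathrm{Id}\},\qquad \gamma(X,Y)=(\gamma X,Y\gamma^{-1}).
\]
This space is homotopy equivalent to $SO(n)/SO(2)$, so it is simply connected. Let $X_1,\dots,X_q$ be the columns of $X$. At each point there are two mutually dual planes
\[
V=\ker Y,\qquad V^*=\{\eta\in(\R^n)^*:\ \eta X=0\},
\]
and $\R^n=\im X\oplus V$. The formula $\ep(v,v')=\det(X_1,\dots,X_q,v,v')$ defines an area form on $V\cong\R^n/\im X$.

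Let $\F$ and $\F'$ be the foliations by the level sets of $X$ and of $Y$ respectively. Their leaves are the affine spaces
\[
Y+T\otimes V^*\qquad\text{and}\qquad X+V\otimes T^*.
\]
The plane $V^*$ with its area form is constant along $\F$, and $(V,\ep)$ is constant along $\F'$. In the chart (\ref{chart}) the leaves of $\F$ are the cotangent fibres. The map $(X,Y)\mapsto(Y^t,X^t)$ is equivariant for an automorphism of $G$, and exchanges the two foliations. Every statement below therefore has a dual, which we mark with a prime.

The group $GL(T)$ acts by $(X,Y)\cdot a=(Xa,a^{-1}Y)$. This action commutes with $G$, and preserves both foliations as well as $V$ and $V^*$. The scalars $a=\e^t$ give the \emph{Kaluza--Klein flow} $\varphi_t$. Define a volume on $\Q_n$ as the product of Lebesgue measure in $Y$ and the translation invariant measure which $\ep$ induces on the leaves of $\F'$. It is $G$--invariant. It is also $GL(T)$--invariant, because the two factors are multiplied by $|\det a|^{-n}$ and $|\det a|^{2+q}$.

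\subsection{Closed manifolds}
From here to the end of \S\ref{s_compl}, $M$ is a closed connected manifold locally modelled on $\Q_n$. Let $\tM$ be its universal cover, with deck group $\Gamma$. The developing map
\[
\dev=(X,Y):\tM\to\Q_n
\]
is a local diffeomorphism, equivariant for a homomorphism $\Gamma\to G$. We let $\Gamma$ act on $\R^n$ through this homomorphism. The bundles $V,V^*$, the foliations and the volume pull back to $\tM$ and descend to $M$. So does the vector field generated by any $A\in\End(T)$. As $M$ is closed, this field has a complete volume preserving flow, which we write as $p\mapsto p\cdot\e^{tA}$.

Choose a Riemannian metric on $M$, and a Euclidean norm on the bundle $V\to M$ with area form $\ep$. Give $V^*$ the dual norm. Pull all of these back to $\tM$, and denote the norms at $p$ by $|\cdot|_p$. Note that
\begin{equation}\label{iso}
|\ep(w,\cdot)|_p=|w|_p,\qquad w\in V_p .
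\end{equation}
For $p\in\tM$, and $u$ in $T\otimes V^*_p$ or in $V_p\otimes T^*$, let $p+u$ denote the end point of the lift from $p$ of the segment $\dev(p)+su$, $0\leq s\leq 1$, if this lift exists. The map $(p,u)\mapsto p+u$ is continuous, and its domain is open. We shall use two standard facts.
\begin{enumerate}
\item[(F1)] By compactness there are constants $0<\delta\leq1$ and $C$ with the following property. If $u=c\otimes\eta$ or $u=v\otimes\lambda$, and $|u|_p\leq\delta$, then $p+u$ is defined and lies within distance $C|u|_p$ of $p$. Moreover the norms at $p$ and $p+u$ on $V^*$ in the first case, and on $V$ in the second, differ by a factor of at most $2$.
\item[(F2)] If $p+su$ is defined for $0\leq s<s_0$ but not for $s=s_0$, then it leaves every compact subset of $\tM$ as $s\to s_0$. Indeed, a chart around an accumulation point would extend the lift.
\end{enumerate}

\section{From incomplete leaves to walls}\label{s_walls}
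\subsection{Convexity}
For $p\in\tM$ and $0\neq c\in T$ put
\[
\Omega(p,c)=\{\eta\in V_p^*:\ p+c\otimes\eta\ \text{is defined}\}.
\]
This is an open subset of a plane, star--shaped about $0$. The proof of the next proposition is Carri\`ere's argument \cite{Car}, carried out in a leaf.
\begin{prop}\label{p_conv}
The set $\Omega(p,c)$ is the whole plane, a half--plane, or a strip. If $\eta\in\Omega(p,c)$ and $p'=p+c\otimes\eta$, then $\Omega(p',c)=\Omega(p,c)-\eta$, and $p'+c\otimes\eta'=p+c\otimes(\eta+\eta')$ for $\eta'\in\Omega(p',c)$.
\end{prop}
\begin{proof}
Write $\Omega=\Omega(p,c)$ and $\sigma(\eta)=p+c\otimes\eta$. If a segment $[\eta,\eta']$ lies in $\Omega$, then $\sigma$ provides its lift, so $\sigma(\eta')=\sigma(\eta)+c\otimes(\eta'-\eta)$.

Suppose that $\zeta\notin\Omega$ but $[0,\zeta)\subset\Omega$, and let $\zeta_k\to\zeta$ along this segment. By (F2) the points $p_k=\sigma(\zeta_k)$ leave every compact set. The ellipses
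\[
B_k=\{\eta\in V_p^*:\ |c|\,|\eta|_{p_k}\leq\delta\}
\]
all have the same area. By (F1) we have $\zeta-\zeta_k\notin B_k$. So the minor axis of $B_k$ tends to zero, and the major axis tends to infinity.

If $\Omega$ is not convex, there are independent $\eta_1,\eta_2\in\Omega$ such that the triangle with vertices $0,\eta_1,\eta_2$ is not contained in $\Omega$. Replace $\eta_2$ by its smallest positive multiple with this property. The triangle then lies in $\Omega$, except for some points of the open side $(\eta_1,\eta_2)$. Take one of these points as $\zeta$. The line through $\zeta_k$ parallel to the major axis of $B_k$ meets $[0,\eta_1]\cup[0,\eta_2]$ in a point $\zeta_k'$, and $[\zeta_k,\zeta_k']\subset\Omega$. For large $k$ we have $\zeta_k'-\zeta_k\in B_k$, so $p_k$ is within distance $C\delta$ of $\sigma(\zeta'_k)$. But the points $\sigma(\zeta_k')$ stay in a compact set. This contradiction shows that $\Omega$ is convex.

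Convexity gives $\Omega-\eta\subset\Omega(p',c)$. Exchanging $p$ and $p'$ gives equality, and the last formula follows. Finally, if $\Omega$ has a boundary point $\zeta$, then $\zeta_k+B_k\subset\Omega$, so the closure of $\Omega$ contains a line. Hence $\Omega$ is a half--plane or a strip.
\end{proof}

\subsection{Walls and their propagation}
At a point $p$, every $W\in\R^n$ decomposes as $W=Xc+w$, with $c=YW$ and $w\in V_p$.
\begin{defi}
The vector $W=Xc+w$ is a \emph{wall} at $p$ if $c\neq0$, $w\neq 0$, and
\[
\eta(W)>-1\qquad\text{for all }\eta\in\Omega(p,c).
\]
It is \emph{sharp} if the line $\eta(W)=-1$ lies in the boundary of $\Omega(p,c)$. Let $Z\subset\tM$ be the set of points which have a wall.
\end{defi}
Thus $W$ is a wall if no lifted segment $p+s\,c\otimes\eta$ reaches the locus $YW=0$. By Proposition \ref{p_conv}, $p\in Z$ if and only if some $\Omega(p,c)$ is not the whole plane, and then $p$ has a sharp wall. Non--zero multiples of a wall are walls, and so is $Xc+\theta w$ for $0<\theta\leq1$. Since $\Omega(p\cdot a,a^{-1}c)=\Omega(p,c)$, walls and sharp walls remain so along the flows $p\mapsto p\cdot\e^{tA}$. The domain of $p+u$ is open, so a limit of walls with $c\neq 0$ and $w\neq 0$ is a wall. Finally (F1) gives
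\begin{equation}\label{bound}
|w|_p\leq |c|/\delta .
\end{equation}

\begin{prop}\label{p_prop}
Let $W=Xc+w$ be a wall at $p$. In each of the following cases $p+u$ is defined, and $W$ is a wall at $p+u$.
\begin{enumerate}
\item $u=c\otimes\eta$, where $\eta\in\Omega(p,c)$. In this case a sharp wall stays sharp.
\item $u=b\otimes\eta$, where $b\in T$ and $\eta\in V_p^*$ satisfies $\eta(W)=0$.
\item $u=w\otimes\lambda$, where $\lambda\in T^*$ satisfies $\lambda(c)<1$. The $V$--component of $W$ at $p+u$ is $(1-\lambda(c))w$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) At $p+u$ we have $YW=\kappa c$, where $\kappa=1+\eta(W)>0$. By Proposition \ref{p_conv} the elements of $\Omega(p+u,\kappa c)$ are $\eta'=\kappa^{-1}(\eta''-\eta)$ with $\eta''\in\Omega(p,c)$. The identity $1+\eta'(W)=\kappa^{-1}(1+\eta''(W))$ proves both claims.

For (2) and (3), let $\eta_0\in V_p^*$ be any covector with $\eta_0(W)=-1$. The path $p_s=p+s\,c\otimes\eta_0$ is defined on a maximal interval $[0,s_0)$ with $s_0\leq1$, and leaves every compact set. At $p_s$ the vector $W$ decomposes as $X(1-s)c+w_s$, where $w_s=w+sXc$. By (1) and (\ref{bound}),
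\begin{equation}\label{ws}
|w_s|_{p_s}\leq|c|/\delta .
\end{equation}

(2) Write $\eta=\kappa\,\ep(w,\cdot)=\kappa\,\ep(w_s,\cdot)$, and assume first that $|\kappa|\,|b|\,|c|\leq\delta^2$. By (\ref{iso}) and (\ref{ws}) we have $|u|_{p_s}\leq\delta$. So $p_s+u$ is defined for $s<s_0$, and stays within a bounded distance of $p_s$. This path is the lift from $p+u$ of the segment with direction $c\otimes\eta_0$, and it leaves every compact set. Therefore $\eta_0\notin\Omega(p+u,c)$. As $\eta_0$ was arbitrary, $W$ is a wall at $p+u$. The components $c$ and $w$ have not changed, so the general case follows by dividing $u$ into small equal steps.

(3) Assume first that $|\lambda|\,|c|\leq\delta^2/2$. Put $X'=X+w\otimes\lambda$ and
\[
\mu_s=\frac{\lambda}{1-s\lambda(c)},\qquad \beta_s=\frac{s}{1-s\lambda(c)},\qquad a_s=\mathrm{Id}+\beta_s\,c\otimes\lambda .
\]
By (\ref{ws}) we have $|w_s\otimes\mu_s|_{p_s}\leq\delta$. The matrices $a_s$ lie in a compact part of the one--parameter group generated by $c\otimes\lambda$. Hence the path
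\[
p'_s=(p_s+w_s\otimes\mu_s)\cdot a_s^{-1},\qquad 0\leq s<s_0,
\]
is defined and continuous, starts at $p+u$, and stays within a bounded distance of $p_s$. A direct calculation gives
\[
X+w_s\otimes\mu_s=X'a_s,\qquad a_s(Y+s\,c\otimes\eta_0)=Y+\beta_s\,c\otimes(\eta_0+\lambda Y).
\]
So $p'_s$ lifts an initial part of the segment from $(X',Y)$ to $(X',Y+c\otimes\eta')$, where
\[
\eta'=\frac{\eta_0+\lambda Y}{1-\lambda(c)}.
\]
It leaves every compact set, and so $\eta'\notin\Omega(p+u,c)$. The map $\eta_0\mapsto\eta'$ is a bijection from the line $\{\eta_0X=0,\ \eta_0(W)=-1\}$ onto the line $\{\eta'X'=0,\ \eta'(W)=-1\}$. Hence $W=X'c+(1-\lambda(c))w$ is a wall at $p+u$. For general $\lambda$, the $V$--component of $W$ along the segment is $(1-\tau\lambda(c))w$, $0\leq\tau\leq1$. The factor has a positive lower bound, so finitely many small steps suffice.
\end{proof}

\subsection{The hyperplane of a wall}
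\begin{prop}\label{p_hyp}
Let $p\in Z$.
\begin{enumerate}
\item The $V$--components of any two walls at $p$ are proportional. Thus the hyperplane $\Pi(p)=\im X+\R W$ in $\R^n$ does not depend on the wall $W$.
\item A neighbourhood of $p$ in its leaf of $\F$ lies in $Z$, and $\Pi$ is constant on it.
\end{enumerate}
\end{prop}
\begin{proof}
(1) If two walls $W,W'$ had independent $V$--components, there would be $\eta\in V_p^*$ with $\eta(W)=-1$ and $\eta(W')=0$. Proposition \ref{p_prop}(2), applied to $W'$, shows that $\eta\in\Omega(p,YW)$. This is impossible as $W$ is a wall.

(2) Let $W=Xc+w$ be a wall at $p$, and choose $\eta_0\in V_p^*$ with $\eta_0(W)=-1$. Let $p'=p+b\otimes\eta_0$, where $b\neq0$ is small. If $p'\notin Z$, then $b'\mapsto p'+b'\otimes\eta_0$ is defined and continuous on all of $T$, and takes $-b$ to $p$. It therefore lifts the segment from $p$ with direction $c\otimes\eta_0$, which is impossible. So $p'$ has a wall $W'$.

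Suppose that $W$ and $W'$ are independent modulo $\im X$. Write $\eta_0=\eta-\eta'$, where $\eta,\eta'\in V^*_p$ and $\eta(W)=\eta'(W')=0$. By Proposition \ref{p_prop}(2) the points $p+b\otimes\eta$ and $p'+b\otimes\eta'$ are defined, and have walls $W$ and $W'$ respectively. By Proposition \ref{p_conv} they are the same point, which contradicts (1). Hence $\Pi(p')=\Pi(p)$.

Now let $0\neq\eta_1\in V_p^*$ annihilate $\Pi(p)$. The points $(p+b\otimes\eta_0)+b'\otimes\eta_1$, with $b,b'$ small, fill a neighbourhood of $p$ in its leaf. Proposition \ref{p_prop}(2) finishes the proof.
\end{proof}

\section{The volume of the set of walls}\label{s_null}
The set $Z$ is not obviously closed. We enlarge it by adding the end points of the rays which it contains by Proposition \ref{p_prop}(3). For $1\leq i\leq q$ let $K_i(p)$ be the set of $w\in V_p$ such that $Xc+w$ is a wall at $p$ for some $c$ with $\lambda_i(c)=1$ and $|c|\leq\sqrt q$. By Proposition \ref{p_hyp} and (\ref{bound}),
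\begin{equation}\label{K}
K_i(p)\ \text{lies in a line, and}\ |w|_p\leq\sqrt q/\delta\ \text{on}\ K_i(p).
\end{equation}
Call a pair $(p,v)$, with $0\neq v\in V_p$, an \emph{$i$--ray} if for all $\tau>0$ the point $p+\tau v\otimes\lambda_i$ is defined and
\[
-\tau v\in K_i(p+\tau v\otimes\lambda_i).
\]
This property is unchanged if $v$ is multiplied by a positive number. Let $\cR_i$ be the set of initial points $p$ of $i$--rays, and let $\cR=\cR_1\cup\dots\cup\cR_q$.

\begin{prop}\label{p_null}
The set $\cR$ is closed and $\Gamma$--invariant, contains $Z$, and has measure zero.
\end{prop}
The monotonicity used in Step 2 below is the mechanism behind the theorem of Klee and Martin \cite{KM} on the end points of disjoint segments in the plane.
\begin{proof}
Invariance is clear. If $p\in Z$, rescale a wall $Xc+w$ so that the coordinate of $c$ with largest modulus is $\lambda_i(c)=1$. By Proposition \ref{p_prop}(3), $(1+\tau)w\in K_i(p-\tau w\otimes\lambda_i)$, and therefore $\tau w$ lies in this set as well. So $(p,-w)$ is an $i$--ray, and $Z\subset\cR$.

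Let $(p,v)$, with $v\neq 0$, be a limit of $i$--rays. As long as $p+\tau v\otimes\lambda_i$ is defined, $-\tau v$ belongs to $K_i$ at that point, because limits of walls are walls. By (\ref{K}) the norm of $v$ there is at most $\sqrt q/(\delta\tau)$, so by (F1) the path is defined for all $\tau>0$. Thus the $i$--rays form a closed set of non--zero vectors, and $\cR$ is closed.

Suppose that $\cR_i$ has positive measure, and write $\lambda=\lambda_i$.

\emph{Step 1: coordinates.} Consider the planes $X+V\otimes\lambda$. Locally they are labelled by a parameter $\beta$, and carry affine coordinates $(\xi,h)$ which depend smoothly on $\beta$. The volume is $\rho(\beta)\,d\beta\,d\xi\,dh$ for some function $\rho$. By a countable covering argument we can choose such coordinates, and a compact coordinate box in $\tM$ on which $1\leq h\leq2$, with the following property. If $\widehat D$ is the compact set of $i$--rays $(p,v)$ with $p$ in the box and
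\[
v=(m,1),\qquad |m|\leq 1,
\]
then the set $D$ of their initial points has positive measure. For $N\geq2$ let $D_N$ be the compact set of points
\[
p+(N-1)h(p)\,v\otimes\lambda,\qquad (p,v)\in\widehat D .
\]
Each of them is the point at height $Nh(p)$ on its ray. By the dual of Proposition \ref{p_conv}, two points on rays from $\widehat D$ coincide if they have the same image under $\dev$.

\emph{Step 2: $\vol(D_N)\geq N\vol(D)$.} Take two rays from $\widehat D$ with the same $\beta$, which start at $(\xi,h)$ and $(\xi',h)$ with $\xi<\xi'$. Their slopes satisfy $m\leq m'$. Otherwise they would cross, and $K_i$ would contain two independent vectors at the crossing point. So at height $Nh$ they are at least $\xi'-\xi$ apart. It follows that the slice of $D$ at $(\beta,h)$ is the image of the slice of $D_N$ at $(\beta,Nh)$ under a $1$--Lipschitz map. Fubini's theorem gives the inequality.

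\emph{Step 3: the fibres of $D_N\to M$ have size bounded independently of $N$.} Let
\[
r=p+\tau v\otimes\lambda,\qquad r'=p'+\tau'v'\otimes\lambda
\]
be points of $D_N$ with $\gamma r=r'$, $\gamma\in\Gamma$. Note that $1/2\leq\tau'/\tau\leq2$. By (\ref{K}) we have $\gamma v=\kappa v'$ for some $\kappa\neq0$. Assume that $\kappa>0$. After exchanging $r$ and $r'$ if necessary, $\kappa\tau\geq\tau'$. Then $\kappa\geq1/2$, and
\[
p'=\gamma(p+\sigma v\otimes\lambda),\qquad \sigma=\tau-\tau'/\kappa\geq0 .
\]
If $\sigma>0$ then $-\sigma\kappa v'\in K_i(p')$. Since $|v'|_{p'}$ has a positive lower bound on $\widehat D$, (\ref{K}) gives $\sigma\leq\sigma_0$ for a constant $\sigma_0$ independent of $N$. The set
\[
D'=\{p+\sigma v\otimes\lambda:\ (p,v)\in\widehat D,\ 0\leq\sigma\leq\sigma_0\}
\]
is compact, and $\gamma$ lies in the finite symmetric set $S=\{\gamma\in\Gamma:\gamma D'\cap D'\neq\emptyset\}$. Now choose a ray for each point of $D_N$ over a given point of $M$. These points fall into two classes according to the orientation of the ray, and each class has at most $|S|$ elements.

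Steps 2 and 3 give $N\vol(D)\leq2|S|\vol(M)$ for all $N$, which is absurd.
\end{proof}

\section{Recurrence of the Kaluza--Klein flow}\label{s_rec}
The leaves of $\F'$ in $\tM$ are the components of the level sets of $Y$. We call a leaf \emph{complete} if $\dev$ maps it diffeomorphically onto the affine space $X+V\otimes T^*$. A leaf which does not meet the dual set $Z'$ is complete, because the commuting fields $v\otimes\lambda_j$ are then complete on it.

\subsection{Walls in a typical leaf}\label{s_par}
\begin{prop}\label{p_par}
For almost every $Y\in\Hom(\R^n,T)$, each leaf $L$ of $\F'$ over $Y$ is complete, and the line $\Pi(p)\cap\ker Y$ is the same for all $p\in L\cap Z$.
\end{prop}
\begin{proof}
Call $p\in\tM$ \emph{regular} if the upper density of the set
\[
\{t\geq0:\ \operatorname{dist}(\varphi_{-t}p,\cR)\leq r\}
\]
tends to zero as $r\to0$. The image of $\cR$ in $M$ is compact and has measure zero, so the volume of its $r$--neighbourhood tends to zero. By Birkhoff's ergodic theorem almost every point is regular.

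Apply Fubini's theorem in countably many foliation charts. For almost every $Y$, in each leaf $L$ over $Y$ almost every point is regular, and almost no point lies in $Z'$; the latter uses the dual of Proposition \ref{p_null}. By the dual of Proposition \ref{p_hyp}(2) the set $L\cap Z'$ is open in $L$. So it is empty, and $L$ is complete.

Fix such a leaf, and a Euclidean norm $\|\cdot\|$ on $V=\ker Y$. Suppose that $o_1,o_2\in L$ have walls with independent $V$--components $w_1,w_2$. Choose closed symmetric cones $C_1,C_2\subset V$, with $w_j$ in the interior of $C_j$, which meet only at $0$. By Proposition \ref{p_prop}(3) we have $o_j+w_j\otimes\lambda\in Z$ for all small $\lambda$. If $\|v\|=1$ and $v\notin C_j$, every small element of $V\otimes T^*$ can be written as $w_j\otimes\lambda'-v\otimes\lambda$ with $\lambda,\lambda'$ small, uniformly in $v$. Hence there are regular points $p_j\in L$, close to $o_j$, such that
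\begin{equation}\label{hit}
\|v\|=1,\ v\notin C_j\quad\Longrightarrow\quad p_j+v\otimes\lambda\in Z\ \text{ for some }|\lambda|\leq1 .
\end{equation}

As both points are regular, there are $0<r\leq\delta$ and $t_k\to\infty$ such that $\varphi_{-t_k}p_1$ and $\varphi_{-t_k}p_2$ are at distance more than $Cr$ from $\cR$. Consider the ellipses
\[
B^j_k=\{v\in V:\ |\e^{-t_k}v|_{\varphi_{-t_k}p_j}\leq r\}.
\]
We have $\varphi_{-t}(p+v\otimes\lambda)=\varphi_{-t}p+\e^{-t}v\otimes\lambda$, and $Z\subset\cR$ is invariant under the flow. So (F1) shows that $p_j+v\otimes\lambda\notin Z$ for $v\in B_k^j$ and $|\lambda|\leq1$. By (\ref{hit}),
\begin{equation}\label{cone}
\text{every }v\in B^j_k\text{ with }\|v\|\geq1\text{ lies in }C_j .
\end{equation}

The form $\ep$ at $\varphi_{-t}p$ is $\e^{-qt}$ times the form $\ep$ at $p$. Thus the area of $B^j_k$, measured by the form $\ep$ of $L$, is $\pi r^2\e^{nt_k}$, which tends to infinity. So there are $v^j_k\in B^j_k\cap C_j$ with $\|v^j_k\|\to\infty$. The angle between $C_1$ and $C_2$ is positive, and $L$ is an affine space. Therefore
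\[
p_1+v^1_k\otimes\lambda^1_k=p_2+v^2_k\otimes\lambda^2_k\qquad\text{for some }\lambda_k^1,\lambda^2_k\to0 .
\]
Apply $\varphi_{-t_k}$ to this identity. For large $k$ both displacements then have size at most $\delta$, and (F1) gives $B^2_k\subset4B^1_k$. The convex set $B^1_k$ now contains $\pm v^1_k$ and $\pm v^2_k/4$, so it contains the unit disc for large $k$. This contradicts (\ref{cone}).
\end{proof}

\subsection{There are no walls}\label{s_none}
\begin{prop}\label{p_none}
The sets $Z$ and $Z'$ are empty.
\end{prop}
\begin{proof}
By duality it is enough to treat $Z$. Suppose that $p_0\in Z$, and let $\Pi_0=\Pi(p_0)$. Consider the points $(p_0+u)\cdot\e^A$, with $u\in T\otimes V^*$ and $A\in\End(T)$ small. They form a submanifold $\Sigma$, which $Y$ maps diffeomorphically onto an open set $\cO\subset\Hom(\R^n,T)$. By Proposition \ref{p_hyp}(2), $\Sigma\subset Z$ and $\Pi=\Pi_0$ on $\Sigma$.

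Two distinct hyperplanes meet in a subspace of codimension two, and this subspace meets the plane $\ker Y$ trivially for almost every $Y$. The orbit $\Gamma\Pi_0$ is countable. So there is a Borel set of full measure, whose elements we call \emph{generic}, such that for generic $Y$ the conclusion of Proposition \ref{p_par} holds, and the lines $\Pi\cap\ker Y$, $\Pi\in\Gamma\Pi_0$, are pairwise distinct. Consequently
\begin{equation}\label{one}
\text{on a leaf of $\F'$ over a generic $Y$, the map $\Pi$ takes at most one value in $\Gamma\Pi_0$.}
\end{equation}

\emph{The case $n\geq4$.} For $\Pi'\in\Gamma\Pi_0$ let $S(\Pi')$ be the union of the leaves of $\F'$ which contain a point $p\in Z$ with $\Pi(p)=\Pi'$. These sets are $\sigma$--compact, are permuted by $\Gamma$, and are invariant under the flows $p\mapsto p\cdot\e^{tA}$. Let $U$ be the set of points which belong to exactly one of them. The leaves through $\Sigma$ fill an open set, so $U$ has positive measure by (\ref{one}). For $p\in U\cap S(\Pi')$ choose a linear form $\ell$ with kernel $\Pi'$, and put
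\[
f(p)=|\ell(X_1)|/|\ell(X_2)| .
\]
This measurable function is $\Gamma$--invariant, and is finite and non--zero almost everywhere on $U$. For $A=\mathrm{diag}(1,0,\dots,0)$ it satisfies $f(p\cdot\e^{tA})=\e^tf(p)$. This contradicts the Poincar\'e recurrence theorem for a volume preserving flow on $M$.

\emph{The case $n=3$.} Now $T=\R$, and a complete leaf $L$ of $\F'$ is the plane $\{X:YX=1\}$ in $\R^3$. Let $W$ be a wall at $p\in L$. By Proposition \ref{p_prop}(3) it is a wall at every point of the open ray which starts at $W/YW$ and passes through $X(p)$. This ray lies on the line $L\cap\Pi(p)$.

Suppose that sharp walls $W$ at $p$ and $W'$ at $p'$ define rays in $L$ on the same line and with the same orientation. Then the rays have the same origin. For otherwise one ray strictly contains the other, say the ray of $W'$ contains that of $W$. Normalise $YW=YW'=1$. Then $W=X+w$ and $W'=X+\theta w$ are both walls at $p$, with $\theta>1$, so $W$ is not sharp.

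Choose a sharp wall $W$ at $p_0$. By Proposition \ref{p_prop}(1) it is sharp at every point of $\Sigma$. For $Y\in\cO$ let $L_Y$ be the leaf through the point of $\Sigma$ over $Y$. If $Y$ is generic then $L_Y$ is complete, and contains a point $m(Y)$ with $X=W/YW$, which is reached from $\Sigma$ along a segment. Shrink $\cO$ to a small neighbourhood of one generic element. Then $m$ is defined and continuous on $\cO$, and $m(\cO)$ is disjoint from its translates by non--trivial elements of $\Gamma$.

Let $U$ be the union of the leaves $L_Y$ with $Y\in\cO$ generic. Each has infinite area, so $\vol(U)=\infty$. Suppose that three distinct points $r_j\in L_{Y_j}\subset U$ have the same image in $M$, say $\gamma_jr_j=r_1$ for $j=1,2,3$. Then $\gamma_jL_{Y_j}=L_{Y_1}$. So the leaf $L_{Y_1}$ contains three rays, defined by the sharp walls $\gamma_jW$, with origins $\gamma_jm(Y_j)$. By (\ref{one}) they lie on one line. Two of them have the same orientation, and hence the same origin. This forces $\gamma_j=\gamma_k$, and so $r_j=r_k$, for some $j\neq k$. Thus $U\to M$ is at most two--to--one, and $\vol(U)\leq2\vol(M)<\infty$. This is a contradiction.
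\end{proof}

\section{Completeness}\label{s_compl}
\begin{proof}[Proof of Theorem \ref{th_main}]
Let $\widehat M\to\tM$ be the bundle of bases $(v_1,v_2)$ of $V$ with $\ep(v_1,v_2)=1$. The matrix with columns $X_1,\dots,X_q,v_1,v_2$ defines a local diffeomorphism $\widehat M\to G$ which covers $\dev$. Pull the left--invariant vector fields back to $\widehat M$. The Lie algebra $\mathfrak{sl}(n,\R)$ has a basis $E_1,\dots,E_d$ consisting of elements of four kinds:
\begin{itemize}
\item elements of $\mathfrak{sl}(2,\R)$, which move along the fibres of $\widehat M$;
\item elements of $\End(T)$, made trace--free by a scalar on $V$, which cover the flows $p\mapsto p\cdot\e^{tA}$;
\item the generators of $X_j\mapsto X_j+sv_a$, which cover the paths $p+s\,v_a\otimes\lambda_j$;
\item the generators of $v_a\mapsto v_a+sX_j$, which cover paths of the form $p+s\,c\otimes\eta$.
\end{itemize}
The fields of the first two kinds are complete. The others are complete by Proposition \ref{p_none}.

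The products $\exp(s_1E_1)\cdots\exp(s_dE_d)$, with $s$ in a small cube, parametrise a neighbourhood $\mathcal N$ of the identity in $G$. Composing the corresponding flows, we obtain through every point of $\widehat M$ over $g\in G$ a section over $g\mathcal N$. As $\mathcal N$ does not depend on the point, $\widehat M\to G$ is a covering. Every path in $\Q_n$ lifts to $G$, so $\dev$ has the path lifting property, and is a covering too. Since $\Q_n$ is simply connected, $\dev$ is a diffeomorphism. Thus $M$ is the quotient of $\Q_n$ by a discrete subgroup of $G$ which acts properly discontinuously and cocompactly. This contradicts Theorem \ref{th_quot}.
\end{proof}

\section{Curved projective surfaces}\label{s_curved}
We return to the notation of \S\ref{s_lift}. In two dimensions the Cotton tensor $\nabla_{[A}P_{B]C}$ is projectively invariant, and it vanishes exactly when the projective structure is flat. Write it as $(dx^0\wedge dx^1)\otimes C_Adx^A$.

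\begin{proof}[Proof of Theorem \ref{th_curved}]
Suppose that a closed manifold $M$ has such an atlas. In each chart define
\[
\chi=\e^{-3t}C_Adx^A ,
\]
so that $\nu\otimes\chi$ is the pull--back of the Cotton tensor. The transition maps preserve $\alpha$ and $\partial/\partial t$, and they preserve $\nu$ and $\chi$ up to a common sign. From (\ref{forms}) we find
\[
d\chi+3\alpha\wedge\chi=f\nu,\qquad f=\e^{-6t}\big(\partial_0C_1-\partial_1C_0+3z_0C_1-3z_1C_0\big).
\]
So $f$ is a globally defined function on $M$, and $\partial f/\partial t=-6f$. Evaluating this identity at a maximum and at a minimum of $f$ gives $f\equiv0$. Differentiating with respect to $z_A$ now shows that $C_A=0$ in every chart.

The projective structures are therefore flat on the images of the charts, and we may refine the atlas so that it takes values in $Q(\RP^2)=\Q_3/\{\pm1\}$. Local projective transformations of $\RP^2$ are restrictions of elements of $SL(3,\R)$, and by \S\ref{s_lift} their lifts are given by the linear action. Pulling back the covering $\Q_3\to\Q_3/\{\pm1\}$ gives a double cover of $M$ which is locally modelled on $SL(3,\R)/SL(2,\R)$. This contradicts Theorem \ref{th_main}.
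\end{proof}

\end{document}
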